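# Integrated Sensing and Communication with Two Transmitters: The Exact Tradeoff and Its Uncomputability

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the capacity-distortion regions of integrated sensing and communication (ISAC) over two-user multi-access channels (MAC) with generalized feedback and over device-to-device (D2D) channels. Both characterizations involve one channel use and a fixed number of auxiliary random variables subject to a stationarity condition. In an example, the zero-distortion sum-rate exceeds that of the previous ISAC inner bounds by a factor approaching two. Our auxiliary alphabets are unbounded, and we prove that no characterization with computable cardinality bounds exists. In fact, no algorithm approximates, to within any fixed number of bits, the sum-capacity of Shannon's two-way channel or of the MAC with perfect feedback. This holds even for deterministic channels.

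## I. Introduction

In an ISAC system, one waveform both carries data and probes the environment. Kobayashi, Caire and Kramer [1] modeled the echo as generalized feedback and measured the sensing quality by a distortion. For a single transmitter (Tx) and a single receiver (Rx), they found the optimal tradeoff between rate and distortion.

With two Txs the problem is harder, because each Tx can help the other with both tasks. Kobayashi et al. [2] gave a first inner bound for the MAC. Ahmadipour and Wigger [3] enlarged it by letting the Txs exchange compressed echoes. They also derived inner bounds for D2D communication from Han's two-way scheme [4]. Liu et al. [5] further enlarged the MAC region and tightened the outer bound, leaving the capacity-distortion region open.

We first replace these inner bounds by exact regions. Like the D2D bounds in [3], [4], our regions contain a stationarity condition. Salek and Smith [6] recently showed that such a condition makes a single-letter formula exact for the broadcast channel without feedback. We borrow from them the backward recursion and the random-phase converse, and adapt both to feedback and sensing.

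One would like more, namely an exact region with cardinality bounds, such as those accompanying the inner bounds in [3, Theorem 3] and [5, Theorem 1]. Our main technical result shows that this is impossible. The obstruction is already present in two classical special cases: Shannon's two-way channel [7] and the MAC with perfect feedback [8]. For both, multi-letter capacity expressions are known [9].

Uncomputability has recently been established for other networks; see [10] and the survey in its introduction. As reported there, Peng proved that the capacity of the relay channel cannot be uniformly approximated to within one bit. This covers MACs with general feedback. It does not cover two-terminal networks, nor perfect feedback, under which the relay capacity is known.

Our proof starts from the undecidability of subgroup tests [11], [12]. It uses the dependence balance of Hekstra and Willems [13] and a Fourier argument in the manner of Kalai [14] and Friedgut, Kalai and Naor [15]. The work [16] on quantum capacity also draws on [11], [12], [15], which suggested these tools to us.

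*Summary of Contributions and Outline of this Article:*

- Section II describes the MAC model.
- Section III presents an optimal scheme, the capacity-distortion region (Theorem 1), and an example that separates it from [3], [5].
- Section IV gives the capacity-distortion region for D2D communication (Theorem 2).
- Section V shows that neither region is computable, even approximately and even for deterministic channels with a common output (Theorem 4 and Corollary 1).

*Notations:* We write $[n]=\{1,\dots,n\}$, $X^n=(X_1,\dots,X_n)$, and $\bar k=3-k$ for $k\in\{1,2\}$. All alphabets are finite. Logarithms are to base 2, except in Appendix C. A *$p$-random set* contains each element independently with probability $p$.

## II. Multiple-Access Channel with Generalized Feedback: System Model

We use the model of [3]. The state pairs $(S_{1,i},S_{2,i})$ are i.i.d. according to $P_{S_1S_2}$, and the channel $P_{YZ_1Z_2|S_1S_2X_1X_2}$ is memoryless. The messages $W_k\in[2^{nR_k}]$ are uniform and independent of each other and of the states.

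Tx $k$ sends $X_{k,i}=\Omega_{k,i}(W_k,Z_k^{i-1})$ and computes an estimate $\hat S_k^n$ from $(X_k^n,Z_k^n)$. The Rx decodes both messages from $Y^n$. The distortion functions $d_1,d_2$ are bounded.

**Definition 1.** A tuple $(R_1,R_2,D_1,D_2)$ is achievable if some sequence of codes has vanishing error probability and
$$\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\mathbb E\,d_k(S_{k,i},\hat S_{k,i})\le D_k,\qquad k=1,2. \tag{1}$$
The capacity-distortion region $\mathcal{CD}$ is the closure of the set of achievable tuples.

**Remark 1 (On the Estimators).** Giving $W_k$ to estimator $k$ does not change $\mathcal{CD}$. Indeed, $w_k$ enters the joint pmf only through the factor $P(w_k)\prod_i\mathbb 1\{x_{k,i}=\Omega_{k,i}(w_k,z_k^{i-1})\}$. Hence $W_k$ is independent of the states given $(X_k^n,Z_k^n)$.

## III. An Optimal ISAC Scheme for the MAC

### A. Previous Inner Bounds

The region of [5, Theorem 1] contains that of [3, Theorem 3], by [5, Theorem 2]. In it, $(U_1,X_1)$ and $(U_2,X_2)$ are independent given $U_0$. Compression variables $(V_{k,c},V_{k,p})$ are generated from $(\underline U,X_k,Z_k)$, where $\underline U=(U_0,U_1,U_2)$. Estimator $k$ is a function of $(X_k,Z_k,U_{\bar k},V_{\bar k,c})$. The rate constraints imply
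$$R_k\le I(U_k;Z_{\bar k}|U_0U_{\bar k}X_{\bar k})-I(V_{k,c};X_kZ_k|\underline UX_{\bar k}Z_{\bar k})+I(X_k;X_{\bar k}YV_{1,c}V_{2,c}V_{\bar k,p}|\underline U). \tag{2}$$

If $Z_1=Z_2=Y$, the last term equals $I(X_k;Y|\underline UX_{\bar k})+I(X_k;V_{k,c}|\underline UX_{\bar k}Y)$. Then (2) becomes the Cover–Leung constraint [8]
$$R_k\le I(X_k;Y|X_{\bar k}U_0). \tag{3}$$
For pure communication, input correlation that is not mediated by a common codeword is known to improve on [8]; see [17]. Our scheme admits every correlation that the Txs can sustain with finite memories.

### B. The Proposed Scheme

Let $U_k$ be a codeword letter, $M_k$ a memory at Tx $k$, and $T$ a memory at the Rx. Let $V_k$ summarize the present and future observations of Tx $k$. A prime denotes the same variable one step later. Put
$$\Theta=(U_1,U_2,M_1,M_2,T),\qquad O_k=(U_k,M_k,Z_k).$$
Choose a pmf
$$P_\Theta\,P_{U_1'|U_1}P_{U_2'|U_2}\,P_{S_1S_2}\,P_{YZ_1Z_2|S_1S_2X_1X_2}\,P_{V_1'|\Theta'}P_{V_2'|\Theta'} \tag{4}$$
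and functions
$$X_k=f_k(U_k,M_k),\quad M_k'=g_k(O_k),\quad T'=g(T,Y),\quad V_k=\psi_k(O_k,V_k') \tag{5}$$
that satisfy the stationarity condition
$$P_{\Theta V_k}=P_{\Theta'V_k'},\qquad k=1,2. \tag{6}$$

*1) Code construction:* Use $B$ blocks of length $N$. For each block, draw an initial value $\Theta_1\sim P_\Theta$, known to all terminals. For each message of Tx $k$ and each block, draw a Markov path $U_k^{N+1}$ with kernel $P_{U_k'|U_k}$, started at the $U_k$-component of $\Theta_1$.

*2) Operations at the Txs:* In each block, Tx $k$ initializes its memory from $\Theta_1$ and follows the path of its message. It sends $f_k(U_{k,i},M_{k,i})$ and updates its memory by $g_k$. At the end of the block, it forms the Bayes estimate of each state from $(\Theta_1,O_k^N)$.

*3) Decoding at the Rx:* The Rx treats each block as one letter and decodes each message separately by joint typicality.

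Appendix A analyzes the scheme and proves the converse.

**Theorem 1 (Capacity-Distortion Region of the MAC).** *The region $\mathcal{CD}$ is the closure of the set of nonnegative tuples satisfying*
$$R_k\le I(U_k;T,Y\mid U_k'),\qquad D_k\ge\mathbb E\,d_k\big(S_k,\phi_k(O_k,V_k')\big),\qquad k=1,2, \tag{7}$$
*for some functions $\phi_1,\phi_2$ and some finite random variables obeying (4)–(6).*

**Remark 2 (Cardinalities).** As in [6], the converse stores a block code in the auxiliary variables, so it does not bound their alphabets. Corollary 1 shows that no computable bound exists.

### C. Example

**Example 1.** Tx 1 inputs two *points* $(\xi,r),(\eta,v)\in\mathbb F_2^d\times\mathbb F_2$. Tx 2 inputs two affine functions $\ell,\lambda:\mathbb F_2^d\to\mathbb F_2$. The state $S_1=S_2=S$ is a uniform bit, and the distortion is Hamming. All terminals observe
$$Y=Z_1=Z_2=\big(\gamma,\ \lambda,\ \eta,\ S\cdot\mathbb 1\{\lambda(\eta)=v\}\big),\qquad\gamma=\ell(\xi)-r. \tag{8}$$
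*At $D_1=D_2=0$, the region $\mathcal{CD}$ is the square $R_1,R_2\le d+1$, whereas the closures of the regions in [3], [5] satisfy $R_1+R_2\le d+2$.*

For achievability, draw $(\xi,r,\ell)$ uniformly and afresh at each step, and mark previous values by a minus sign. Choose
$$U_1=(\xi,r,\xi^-,r^-),\qquad U_2=(\ell,\ell^-),\qquad M_1=T=\gamma^-,$$
with $M_2,V_1,V_2$ constant. Send $(\eta,v)=(\xi^-,r^-+\gamma^-)$ and $\lambda=\ell^-$. Then $\lambda(\eta)=v$, so the state is always observed. Moreover, $(T,Y)$ determines $(\xi^-,r^-,\ell^-)$, so both mutual informations in (7) equal $d+1$.

For the converse, note that every estimator errs with probability $1/2$ when $\lambda(\eta)\ne v$. Vanishing distortion thus forces the average probability of this event to vanish. The time averages of $H(Y_i|X_{\bar k,i},S_i)$, which bound $R_k$, are then at most $d+1+o(1)$.

Finally, consider independent inputs with $\lambda(\eta)=v$ almost surely. Let the support of $\eta$ span an affine space of dimension $a$. All possible $\lambda$ agree on this space, so $H(\eta)\le a$ and $H(\lambda)\le d-a$. Hence
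$$I(X_1;Y|X_2)+I(X_2;Y|X_1)\le d+2.$$
By compactness, this holds up to $o(1)$ for independent inputs with $\Pr(\lambda(\eta)\ne v)=o(1)$. Conditioning on $U_0$ and using (3) proves the last claim.

## IV. Device-to-Device Communication (The Two-Way Channel)

The D2D model of [3] has no Rx and no output $Y$. Terminal $k$ encodes and estimates as in Section II, and it decodes $W_{\bar k}$ from $(W_k,Z_k^n)$. We use the scheme of Section III-B, with Terminal $\bar k$ decoding $W_k$ from its observations $O_{\bar k}^N$ in the $B$ blocks.

**Theorem 2 (Capacity-Distortion Region for D2D).** *The D2D capacity-distortion region is the closure of the set of nonnegative tuples satisfying*
$$R_k\le I(U_k;O_{\bar k}\mid U_k'),\qquad D_k\ge\mathbb E\,d_k\big(S_k,\phi_k(O_k,V_k')\big),\qquad k=1,2, \tag{9}$$
*for some $\phi_1,\phi_2$ and some finite random variables obeying (4)–(6) with $T$ and $Y$ constant.*

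The proof is in Appendix A.

## V. No Computable Characterization Exists

In Example 1, one channel use *issues a token*. That is, it leaves Tx 1 with a point on the graph of a function held by Tx 2. A later use *redeems* the token. We now build channels with many types of tokens, in which the order of redemption must solve an undecidable combinatorial problem.

### A. Subgroup Tests and Pointer Formulas

We use the following result. It is obtained from [11, Theorems 7.3 and 7.4 and the proof of Corollary 7.5] by merging all challenges of positive probability into one. Theorem 7.4 of [11] is proved in [12].

**Theorem 3 (Bowen, Chapman, Lubotzky, Vidick).** *From a Turing machine $\mathsf M$ one can compute a finite set $\Sigma$, a finite subset $\mathcal K$ of the free group on $\Sigma$, and a family $\mathcal D$ of subsets of $\mathcal K$, with the following property. In an action of the free group on a nonempty finite set, call a point $x$ accepted if $\{w\in\mathcal K:w\cdot x=x\}\in\mathcal D$.*

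- *If $\mathsf M$ halts, then in some such action all points are accepted.*
- *Otherwise there is $\delta_0>0$ such that in every such action at least a fraction $\delta_0$ of the points is not accepted.*

A *formula* $\Phi$ over a finite alphabet is built by AND and OR from equations $u=w$ between nonempty words. A *pointer system* assigns to each letter $a$ a map $\pi_a$ of $\{0,\dots,n\}$ into itself, with $\pi_a(0)=0$ and $\pi_a(j)<j$ for $j\in[n]$. Put $\pi_{a_1\cdots a_l}=\pi_{a_1}\circ\dots\circ\pi_{a_l}$. The equation $u=w$ holds at $j$ if $\pi_u(j)=\pi_w(j)$.

A pointer system is a *$\delta$-model* of $\Phi$ if each $\pi_a$ takes at least $(1-\delta)n$ nonzero values and $\Phi$ holds at $(1-\delta)n$ or more points of $[n]$. We call $\Phi$ *satisfiable* if it has a $\delta$-model for every $\delta>0$. We call it *triangular* if all its equations have the form $ab=c$, for letters $a,b,c$ with $c\notin\{a,b\}$.

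**Lemma 1.** *From $\mathsf M$ one can compute a triangular formula that is satisfiable if and only if $\mathsf M$ halts.*

The proof is in Appendix B.

### B. The Channel

Fix a triangular formula $\Phi$ and an integer $L\ge1$. There is one *simple type* for each letter. There are two *composite types* $\tau',\tau''$ for each equation $\tau$ of $\Phi$. Number the types $1,\dots,m$, with the letters first, then all $\tau'$, then all $\tau''$. Let $q=2^{3mL}$.

An input of Tx 1 consists of:

- for each type $t$, two *serial numbers* $\zeta_t^\circ,\zeta_t\in\{0,1\}^{tL}$ and two elements $r_t,v_t\in\mathbb F_q$;
- for each equation $\tau=(ab=c)$, two strings $\omega_\tau',\omega_\tau''$ of the same length as $\zeta_c$.

These define *issued labels* $\xi_t$ and *redeemed labels* $\eta_t$:
$$\begin{aligned}
\xi_a&=\zeta_a^\circ, & \eta_a&=\zeta_a,\\
\xi_{\tau'}&=(\zeta^\circ_{\tau'},\xi_a,\xi_c), & \eta_{\tau'}&=(\zeta_{\tau'},\eta_a,\omega'_\tau),\\
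\xi_{\tau''}&=(\zeta^\circ_{\tau''},\xi_b,\omega'_\tau),\qquad & \eta_{\tau''}&=(\zeta_{\tau''},\eta_b,\omega''_\tau).
\end{aligned} \tag{10}$$
The last two fields of a composite label are its *payloads*. A label has at most $3mL$ bits, and we view it as an element of $\mathbb F_q$ through a fixed injection. The alphabet $\mathcal X_1$ contains only those inputs for which $\Phi$ is true when each equation $\tau$ is given the truth value of "$\omega''_\tau=\eta_c$".

An input of Tx 2 consists of two *lines* $\ell_t,\lambda_t$ for each type, that is, affine functions on $\mathbb F_q$. With $\gamma_t=\ell_t(\xi_t)-r_t$, the output is
$$Y=Z_1=Z_2=\begin{cases}(\gamma_t,\lambda_t,\zeta_t)_{t\in[m]}&\text{if }\lambda_t(\eta_t)=v_t\text{ for all }t,\\ \text{erasure}&\text{otherwise.}\end{cases} \tag{11}$$
Put $\rho_1=\sum_{t=1}^m(3m+t)$ and $\rho_2=6m^2$. The *token* $(t,i)$ consists of the point $(\xi_{t,i},r_{t,i})$ and the line $\ell_{t,i}$ that are input at time $i$.

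### C. A Coding Scheme and Its Converse

*1) Code construction:* Take a $\delta$-model of $\Phi$ of size $n$. Set $\pi_{\tau'}=\pi_a$ and $\pi_{\tau''}=\pi_b$ for each $\tau=(ab=c)$, and add all-zero dummy tokens at time 0.

To *freeze* a token means to fix its $(\zeta^\circ,r,\ell)$ to zero. Freeze every token $(t,i)$ with $i$ outside the image of $\pi_t$. For every $j$ at which $\Phi$ fails and every equation $ab=c$, also freeze $(c,\pi_{ab}(j))$ and $(c,\pi_c(j))$. This freezes $O(\delta)n$ tokens. In all other tokens, $(\zeta^\circ,r)$ carries message bits of Tx 1 and $\ell$ carries message bits of Tx 2.

*2) Operations at the Txs:* At time $j$, the Txs issue the tokens $(t,j)$. For $i=\pi_t(j)$, they also send
$$\eta_{t,j}=\xi_{t,i},\qquad v_{t,j}=r_{t,i}+\gamma_{t,i},\qquad\lambda_{t,j}=\ell_{t,i}.$$
These labels have the form (10), with $\omega''_{\tau,j}=\xi_{c,\pi_{ab}(j)}$ and $\eta_{c,j}=\xi_{c,\pi_c(j)}$. The two strings agree whenever $\tau$ holds at $j$, and both are zero whenever $\Phi$ fails at $j$. Since $\Phi$ is monotone, the input lies in $\mathcal X_1$. No erasure occurs.

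*3) Decoding:* The outputs show the serial number and the line of every unfrozen token. Payloads are copies of serial numbers from known positions, so all labels follow. Then $r=\ell(\xi)-\gamma$ follows as well.

Every terminal thus decodes both messages without error, at rates $(1-O(\delta))\rho_kL$. With Lemma 1, this proves part (a) below. Part (b) is proved in Appendix C.

**Theorem 4.** *Let $\Phi$ be the formula of Lemma 1 for a Turing machine $\mathsf M$, and consider the deterministic channel (11).*

*(a) If $\mathsf M$ halts, then for every $L$ the pair $(\rho_1L,\rho_2L)$ lies in the capacity regions of both the MAC with perfect feedback and the two-way channel.*

*(b) If $\mathsf M$ does not halt, there is $\epsilon>0$ such that, for all sufficiently large $L$,*
$$H(Y^n|W_1)+H(Y^n|W_2)\le n(\rho_1+\rho_2-\epsilon)L \tag{12}$$
*for all $n$, all independent $W_1,W_2$, and all encoders. By Fano's inequality, both sum-capacities are then at most $(\rho_1+\rho_2-\epsilon)L$.*

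**Corollary 1 (Uncomputability).** *Fix any $C\ge0$. The following statements hold for both the MAC and the D2D model.*

1. *No algorithm, given a deterministic channel with a common output, lists upper bounds on its sum-capacity whose infimum is within $C$ bits of it. In particular, no algorithm approximates the sum-capacity within a fixed number of bits.*
2. *No characterization of the capacity-distortion region has computable cardinality bounds. This applies to every formula given by finitely many equalities and non-strict inequalities between computable continuous functions of the tuple and a pmf, possibly followed by closure and convex hull.*
3. *No algorithm approximates within $C$ the smallest value of $D_1+D_2$ at zero rates.*

*Proof.* 1) By Theorem 4, $\mathsf M$ does not halt if and only if, for some $L$, some listed bound is below $(\rho_1+\rho_2)L$. Non-halting would thus be semi-decidable, which it is not.

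2) Such a formula expresses the sum-capacity as a maximum over a compact set. On finer and finer grids, discard the cells that provably violate a constraint and bound the sum-rate on the remaining cells. By compactness, these upper bounds converge to the maximum. This contradicts 1).

3) Add independent uniform states $S_{\bar k}\in\{0,1\}^{\rho_kL}$, set $Z_k=(Y,S_{\bar k})$, and let $d_k$ count bit errors. If $\mathsf M$ halts, the Txs can send the states of the previous block as messages, so the smallest value is 0. Otherwise, apply (12) with $(W_k,S_{\bar k}^n)$ in place of $W_k$. The rate-distortion bound for uniform bits then gives $D_1+D_2\ge\epsilon'L$ for some $\epsilon'>0$ and all large $L$. Conclude as in 1). ∎

## VI. Summary and Outlook

We characterized the capacity-distortion regions of ISAC over the MAC and over D2D channels. We also showed that neither region has a computable characterization, even for deterministic channels with a common output. The second result concerns algorithms that work for all channels. We have not exhibited a single channel whose sum-capacity is a noncomputable number, and our proof says nothing about small channels such as the binary multiplying channel. These are natural next questions.

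## Appendix A: Proofs of Theorems 1 and 2

*1) Rates:* Within a block, $\Theta_1,\dots,\Theta_{N+1}$ is a stationary Markov chain, and $T_i$ is a function of $(\Theta_1,Y^{i-1})$. Apply the chain rule backward in time and use the Markov property of the codeword path:
$$\begin{aligned}
I(U_k^{N+1};Y^N|\Theta_1)+H(\Theta)&\ge\sum_{i=1}^N I(U_{k,i};\Theta_1,Y^N\mid U_{k,i+1},\dots,U_{k,N+1})\\
&\ge\sum_{i=1}^N\big[H(U_{k,i}|U_{k,i+1})-H(U_{k,i}|U_{k,i+1},T_i,Y_i)\big]\\
&=N\,I(U_k;T,Y|U_k').
\end{aligned}$$
Over the random code, the blocks are i.i.d. A wrong codeword is independent of the outputs given the initial values. By the packing lemma [18], decoding succeeds as $B\to\infty$ if $NR_k<I(U_k^{N+1};Y^N|\Theta_1)$.

*2) Distortions:* Suppose first that Tx $k$ is told $\Theta_{N+1}$. It can draw $V_{k,N+1}$ from $P_{V_k'|\Theta'}(\cdot|\Theta_{N+1})$ and compute $V_{k,i}=\psi_k(O_{k,i},V_{k,i+1})$ backward. Given $\Theta_{i+1}$, the variable $V_{k,i+1}$ is independent of step $i$. By (6) and backward induction, $(\Theta_{i+1},V_{k,i+1})$ has the law of $(\Theta',V_k')$. Hence $\phi_k(O_{k,i},V_{k,i+1})$ has expected distortion at most $D_k$.

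To remove this help, put $H_l=H(\Theta_{l+1}|\Theta_1,O_k^l)$. The Markov property gives
$$H(\Theta_{N+1}|\Theta_1,O_k^N,S_{k,i},\Theta_{i+1})=H_{N-i},$$
and therefore
$$0\le I(S_{k,i};\Theta_{N+1}|\Theta_1,O_k^N)\le H_N-H_{N-i}.$$
So $H_l$ is nondecreasing. It is bounded by $H(\Theta)$, and hence the average over $i$ of these mutual informations tends to 0 as $N\to\infty$.

Replace $\Theta_{N+1}$ by a sample from its posterior given $(\Theta_1,O_k^N)$. By Pinsker's inequality, this changes the average distortion by $o(1)$. The Bayes estimator does at least as well.

For fixed $N$, the empirical distortions concentrate as $B\to\infty$. Some deterministic code therefore has both a small error probability and the required distortions. Letting $N\to\infty$ and using Remark 1 proves achievability.

*3) Converse:* Given a code of length $n$, let $J$ be uniform on $[n]$. Take the channel variables at time $J$, and set
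$$U_k=(J,W_k),\quad M_k=Z_k^{J-1},\quad T=(J,Y^{J-1}),\quad V_k=(Z_{k,J},\dots,Z_{k,n}).$$
The primed variables are those at time $J+1$. If $J=n$, they are those at time 1 of an independent second use of the code.

Then (5) and (6) hold. Given $\Theta'$, the pair $(V_1',V_2')$ is independent of $\Theta$ and of the current channel variables. No condition involves $V_1'$ and $V_2'$ jointly, so we may redraw them conditionally independently. This gives (4).

The pair $(O_k,V_k')$ determines $(J,W_k,Z_k^n)$ and thus $\hat S_{k,J}$. Also, $U_k'$ reveals $J$, and it determines $U_k$ unless $J=n$. Hence $I(U_k;T,Y|U_k')=\frac1nI(W_k;Y^n)$. Fano's inequality completes the proof of Theorem 1.

*4) D2D:* In part 1, replace $Y^N$ by $O_{\bar k}^N$ and $(T_i,Y_i)$ by $O_{\bar k,i}$. In part 3, $I(U_k;O_{\bar k}|U_k')=\frac1nI(W_k;W_{\bar k},Z_{\bar k}^n)$. Everything else is unchanged. ∎

## Appendix B: Proof of Lemma 1

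Take $\Sigma,\mathcal K,\mathcal D$ from Theorem 3. We may assume that $\mathcal K$ and $\mathcal D$ are nonempty. Write the elements of $\mathcal K$ as nonempty words over the set $\Sigma^\pm$ of generators and their formal inverses. Add two letters $e$ and $\kappa$. Let $\Phi_0$ be the conjunction of
$$es=se,\qquad ss^{-1}=ee\qquad(s\in\Sigma^\pm) \tag{13}$$
and
$$\bigvee_{D\in\mathcal D}\Big[\bigwedge_{w\in D}\big(w=e^{|w|}\big)\wedge\bigwedge_{w\in\mathcal K\setminus D}\ \bigvee_{g\ne g'}\big(\kappa e^{|w|}=e^ge^{|w|}\ \wedge\ \kappa w=e^{g'}w\big)\Big], \tag{14}$$
where $g,g'$ range over $[2|\mathcal K|+1]$.

*1) If $\mathsf M$ halts:* Take an action in which all points are accepted. Greedily choose colors $g(x)\in[2|\mathcal K|+1]$ so that $g(w\cdot x)\ne g(x)$ whenever $w\in\mathcal K$ moves $x$. Order the pairs $(x,l)$, $l\in[N]$, by increasing $l$, and set
$$\pi_s(x,l)=(s\cdot x,l-1),\qquad\pi_e(x,l)=(x,l-1),\qquad\pi_\kappa(x,l)=(x,l-g(x)).$$
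Pairs with a nonpositive second entry are read as 0. Then $\Phi_0$ holds except at boundedly many levels $l$, so this is an $O(1/N)$-model.

*2) If $\Phi_0$ is satisfiable:* In a $\delta$-model, each $\pi_a$ agrees with a permutation $\hat\pi_a$ of $[n]$ outside $\delta n$ points. For each fixed word $w$, it follows that $\pi_w=\hat\pi_w\ne0$ outside $O(\delta)n$ points.

Let $s\in\Sigma$ act as $\hat\pi_e^{-1}\hat\pi_s$. By (13), each $w\in\mathcal K$ acts as $\hat\pi_e^{-|w|}\hat\pi_w$ outside $O(\delta)n$ points. So, for all but $O(\delta)n$ points $j$, the word $w$ fixes $j$ exactly when $\pi_w(j)=\pi_e^{|w|}(j)$.

At such a point, let $D$ witness (14). Every $w\in D$ fixes $j$. If some $w\notin D$ fixed $j$, then $i=\pi_w(j)$ would satisfy $\pi_e^g(i)=\pi_\kappa(i)=\pi_e^{g'}(i)\ne0$. This is impossible because $\pi_e$ decreases every nonzero argument. Thus all but $O(\delta)n$ points are accepted. Since $\delta$ is arbitrary, $\mathsf M$ halts.

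*3) Triangular form:* Introduce a letter $\langle u\rangle$ for every nonempty word $u$ up to a sufficient length. Replace each equation $u=w$, where $|u|\le|w|$, by $\langle e\rangle\langle u\rangle=\langle ew\rangle$. Add the conjuncts $\langle s\rangle\langle u\rangle=\langle su\rangle$ for all old letters $s$. The result $\Phi$ is triangular.

Setting $\pi_{\langle u\rangle}=\pi_u$ turns a $\delta$-model of $\Phi_0$ into an $O(\delta)$-model of $\Phi$. Conversely, in a $\delta$-model of $\Phi$, put $\pi_s=\pi_{\langle s\rangle}$. Outside $O(\delta)n$ points, the added conjuncts give $\pi_{\langle u\rangle}=\pi_u$, and $\pi_e$ can be cancelled. This gives an $O(\delta)$-model of $\Phi_0$. ∎

## Appendix C: Proof of Theorem 4(b)

Suppose that the conclusion fails. Then there is a sequence of strategies with $L\to\infty$ and
$$H(Y^n|W_1)+H(Y^n|W_2)\ge n(\rho_1+\rho_2-o(1))L\ \text{bits}.$$
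We show that $\Phi$ is satisfiable, so that $\mathsf M$ halts. The idea is to disclose random sets of tokens and to observe which redeemed labels become predictable.

Below, $o(1)$ refers to this sequence, with $\Phi$ and any probability $p$ fixed. Constants in $O(\cdot)$ depend only on $\Phi$.

### A. Conventions

Logarithms are now to base $q$. Put $\alpha_t=t/(3m)$ and $\alpha=\sum_t\alpha_t$. Then $\rho_1L$ and $\rho_2L$ bits equal $m+\alpha$ and $2m$ units.

The time $j$ is uniform on $[n]$, independent of everything else, and implicit in every conditioning. Channel variables without a time index are taken at time $j$. We write $\lambda=(\lambda_t)_t$, $\zeta=(\zeta_t)_t$, and $Q_t=(\eta_t,v_t)$.

An unerased output has at most $q^{m+\alpha}$ values given $X_2$, and at most $q^{2m}$ values given $X_1$. So the erasure probability is $o(1)$, and the two entropies above are within $o(n)$ of $2mn$ and $(m+\alpha)n$, respectively.

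Redefine $Y$ as $(\gamma_t,\lambda_t,\zeta_t)_t$ together with the erasure flag. The new output determines the old one. The encoders therefore remain valid, and the two entropies do not decrease. Since the $\gamma_t$ contribute at most $m$ per step,
$$H(\zeta|W_2,Y^{j-1})\ge\alpha-o(1),\qquad H(\lambda|W_1,Y^{j-1})\ge m-o(1). \tag{15}$$

Let $h(A|B)=-\log P(A|B)$, a random variable with mean $H(A|B)$. Write $X\lesssim X'$ if $\mathbb E(X-X')^+=o(1)$, and $X\approx X'$ if $\mathbb E|X-X'|=o(1)$. A relation holds *on an event* if it holds after multiplication by the indicator of that event. If $X\lesssim X'$ and the means differ by $o(1)$, then $X\approx X'$.

Every conditional pmf $K$ satisfies
$$\mathbb E\big[K(A|B)/P(A|B)\big]\le1,\qquad\text{and hence}\qquad h(A|B)\lesssim-\log K(A|B). \tag{16}$$
Thus conditioning reduces $h$ in the sense of $\lesssim$. Also, on the event that $A$ lies in a list computed from $B$, we have $h(A|B)\lesssim\log(\text{list size})$. We apply $h$ only to variables $A$ with $q^{O(1)}$ values, so events of probability $o(1)$, such as erasures, can be ignored.

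We say that $\eta_t$ is *hidden from $B$ on $\mathcal E$* if $\mathbb 1_{\mathcal E}P(\eta_t|B)\to0$ in probability. By (16), it is then hidden from every function of $B$. A sufficient condition is that $h(\zeta_t|B)\approx\alpha_t$ on $\mathcal E$. In particular, by (15), every $\eta_t$ is hidden from $(W_2,Y^{j-1})$.

### B. Three Inequalities

**Lemma 2 (Two Points Determine a Line).** *If $\eta_t$ is hidden from $(\lambda_t,B)$ on $\mathcal E$, then $2h(\lambda_t|Q_t,B)\lesssim h(\lambda_t|B)$ on $\mathcal E$.*

*Proof.* Drop the index $t$. After removing an event of probability $o(1)$, we may assume that on $\mathcal E$ the point $Q$ lies on $\lambda$ and $P(\eta|\lambda,B)\le\delta$, where $\delta=o(1)$.

Condition on an arbitrary event $\mathcal F\subseteq\mathcal E$ of positive probability. Draw $\bar Q$ as a conditionally independent copy of $Q$ given $(\lambda,B)$. Expanding $H(\lambda,\bar Q|Q,B)$ in two ways gives, under this conditioning,
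$$I(Q;\lambda|B)\ge H(\bar Q|Q,B)-H(\bar Q|\lambda,B)=H(\lambda|Q,B)-H(\lambda|Q,\bar Q,B).$$
Two distinct points determine $\lambda$, and $q$ lines pass through one point. The last term is therefore at most $\Pr(\bar Q=Q|\mathcal F)\le\delta/\Pr(\mathcal F)$. Thus
$$\Pr(\mathcal F)\big[2H(\lambda|Q,B,\mathcal F)-H(\lambda|B,\mathcal F)\big]\le\delta.$$

For any $A$ and $B$, on $\mathcal F$ we have $P(A|B,\mathcal F)=P(A|B)\Pr(\mathcal F|A,B)/\Pr(\mathcal F|B)$. Since $0\le-x\log_2x\le1$ on $[0,1]$, the quantities $\Pr(\mathcal F)H(A|B,\mathcal F)$ and $\mathbb E[\mathbb 1_{\mathcal F}h(A|B)]$ differ by at most one bit, which is $o(1)$ units. Now take for $\mathcal F$ the part of $\mathcal E$ where $2h(\lambda|Q,B)>h(\lambda|B)$. ∎

**Lemma 3 (Cost of a Disclosure).** *Suppose that $B_{i+1}$ determines $(B_i,A_i)$ for every $i\in[n]$. For any $\Delta_0,\dots,\Delta_n$, with $\Delta^i=(\Delta_0,\dots,\Delta_i)$,*
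$$I(A_j;\Delta^{j-1}|B_j)\le H(\Delta_j|B_{j+1},\Delta^{j-1})+H(\Delta_0)/n.$$

We call the right side the *cost* of the disclosure. Unless stated otherwise, $\Delta_0$ is constant.

*Proof.* Sum over $i$ the identity
$$H(\Delta^i|B_{i+1})-H(\Delta^{i-1}|B_i)=H(\Delta_i|B_{i+1},\Delta^{i-1})-I(\Delta^{i-1};B_{i+1}|B_i).\qquad∎$$

Until Lemma 9, sets of tokens $\mathcal O\subseteq[m]\times[n]$ are independent of the messages. We put $\mu(\mathcal O)=\mathbb E|\mathcal O|/n$.

Take two such sets $\mathcal O_1,\mathcal O_2$. For each time, take a set $\mathcal J\subseteq[m]$ determined by the messages and the two token sets. The associated *record* $G$ at time $j$ consists of:

- the sets $\mathcal O_1,\mathcal O_2$ and the outputs $Y^{j-1}$;
- the points of the tokens in $\mathcal O_1$ and the lines of the tokens in $\mathcal O_2$ issued before time $j$;
- the values of $(\mathcal J,Q_{\mathcal J})$ before time $j$, where $Q_{\mathcal J}=(Q_t)_{t\in\mathcal J}$.

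**Lemma 4 (Dependence Balance).**
$$I(W_2;Q_{\mathcal J}|G,\mathcal J)+I(W_1;\lambda|G,\mathcal J,Q_{\mathcal J})\le m-\mu(\mathcal O_1\cup\mathcal O_2)+o(1).$$

*Proof.* Appending an item $A$ to the record raises $I(W_1;W_2|G)$ by at most $H(A)$. If $A$ is a function of $(W_k,G)$, it instead lowers this quantity by $I(W_{\bar k};A|G)$.

At each time, append in order: $\mathcal J$, $Q_{\mathcal J}$, $\lambda$, $\zeta$, the disclosed points and lines, the $\gamma_t$, and the erasure flag. Once the point or the line of a token is disclosed, its $\gamma_t$ is a function of one message and the record. Increases therefore come only from undisclosed tokens, at most 1 each, and from the $m+1$ bits of $\mathcal J$ and the flag. The mutual information starts at zero and ends nonnegative, so the decreases cannot exceed the increases. ∎

### C. Which Labels Become Predictable

Define the enlarged views of the two Txs by
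$$\mathsf V_1(\mathcal O)=\big(\mathcal O,W_1,Y^{j-1},(\ell_{t,i})_{(t,i)\in\mathcal O,\,i<j}\big),\qquad
\mathsf V_2(\mathcal O)=\big(\mathcal O,W_2,Y^{j-1},(\xi_{t,i})_{(t,i)\in\mathcal O,\,i<j}\big),$$
and put
$$\beta_t(\mathcal O)=h(\lambda_t|\mathsf V_1(\mathcal O)),\qquad F_t(\mathcal O)=\mathbb 1\big\{P(\eta_t|\mathsf V_2(\mathcal O))\ge2^{-\sqrt L}\big\}.$$
For $\mathcal O\subseteq\mathcal O'$, (16) gives $h(\eta_t|\mathsf V_2(\mathcal O'))\approx0$ on $\{F_t(\mathcal O)=1\}$, and
$$\beta_t(\mathcal O')\lesssim\beta_t(\mathcal O)\lesssim1,\qquad h(\zeta_t|\mathsf V_2(\mathcal O'))\lesssim\alpha_t\big(1-F_t(\mathcal O)\big). \tag{17}$$

**Lemma 5.** *For every $\mathcal O$,*
$$\sum_t\mathbb E\beta_t(\mathcal O^c)\ge\mu(\mathcal O)-o(1)\qquad\text{and}\qquad\beta_t(\mathcal O^c)\lesssim F_t(\mathcal O).$$

*Proof.* Tx 1 knows the point $(\xi,r+\gamma)$ on each issued line, so disclosing that line to Tx 1 costs at most 1. The first claim follows from Lemma 3 and (15).

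Let $G$ be the record for $(\mathcal O_1,\mathcal O_2)=(\mathcal O,\mathcal O^c)$ with $\mathcal J=\emptyset$. Then $(W_1,G)$ is equivalent to $\mathsf V_1(\mathcal O^c)$, and $(W_2,G)$ is equivalent to $\mathsf V_2(\mathcal O)$. Lemma 4 gives $I(W_1;\lambda|G)=o(1)$, so
$$\beta_t(\mathcal O^c)\approx h(\lambda_t|Q_t,G)\approx h(\lambda_t|G).$$
On $\{F_t(\mathcal O)=0\}$, the label $\eta_t$ is hidden from $(\lambda_t,G)$. There Lemma 2 gives $2\beta_t(\mathcal O^c)\lesssim\beta_t(\mathcal O^c)$, so $\beta_t(\mathcal O^c)\approx0$. Elsewhere use $\beta_t\lesssim1$. ∎

For a type $t$ and a $p$-random set $\mathcal I\subseteq[n]$, with $p\in[0,1]$, define
$$\mathcal O_{t,\mathcal I}=([t-1]\times[n])\cup(\{t\}\times\mathcal I),\qquad\alpha^*=\sum_{s<t}\alpha_s+p\alpha_t.$$

**Lemma 6.** *Let $\mathcal O=\mathcal O_{t,\mathcal I}$. Then $F_s(\mathcal O)\approx1$ for $s<t$, $F_s(\mathcal O)\approx0$ for $s>t$, and $\mathbb EF_t(\mathcal O)=p+o(1)$. Moreover, for all $s$,*
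$$h(\zeta_s|\mathsf V_2(\mathcal O))\approx\alpha_s\big(1-F_s(\mathcal O)\big). \tag{18}$$

*Proof.* We use induction on $t$. The claim for $\mathcal O_{t-1,[n]}$ gives $H(\eta_s|\mathsf V_2(\mathcal O))=o(1)$ for $s<t$.

By (10), the payloads of an issued label are parts of labels of lower types at the same time. Disclosing the labels in $\mathcal O$ to Tx 2 therefore costs only their serial numbers, that is, at most $\alpha^*+o(1)$. By Lemma 3 and (15),
$$H(\zeta|\mathsf V_2(\mathcal O))\ge\alpha-\alpha^*-o(1). \tag{19}$$

Put $x_s=\mathbb EF_s(\mathcal O)$. Then (17) and (19) give $\sum_s\alpha_sx_s\le\alpha^*+o(1)$. Lemma 5 gives $\sum_sx_s\ge t-1+p-o(1)$. Subtracting $\alpha_t$ times the second inequality from the first yields
$$\sum_{s<t}(\alpha_t-\alpha_s)(1-x_s)+\sum_{s>t}(\alpha_s-\alpha_t)x_s\le o(1).$$
The $\alpha_s$ increase strictly, so this settles $s\ne t$. The two inequalities then give $x_t=p+o(1)$. Finally, (19) shows that the second bound in (17) is tight in the mean, which gives (18). ∎

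**Lemma 7.** *For $\mathcal O=\mathcal O_{t,\mathcal I}$ and all $s$, we have $F_s(\mathcal O)\beta_s(\mathcal O)\approx0$.*

In words, if the labels in $\mathcal O$ predict a redeemed label, then the lines in $\mathcal O$ predict the corresponding line.

*Proof.* Put $\mathcal J=\{s:F_s(\mathcal O)=1\}$ and $\mu=\mu(\mathcal O)$. Let $G^{(1)}$ be the record for $(\mathcal O,\emptyset)$ with this $\mathcal J$, and let $G^+=(G^{(1)},\mathcal J,Q_{\mathcal J})$. Let $G^{(2)}$ be the record for $(\emptyset,\mathcal O)$ with the empty set in place of $\mathcal J$.

*Step 1: The record $G^{(1)}$ alone predicts $Q_{\mathcal J}$.* Since $v_s=\lambda_s(\eta_s)$ barring an erasure, we have $H(\mathcal J,Q_{\mathcal J}|\mathsf V_2(\mathcal O))=o(1)$. Lemma 3 therefore gives $I(\zeta;G^+|\mathsf V_2(\mathcal O))=o(1)$. By (18), $\eta_s$ is hidden from $(W_2,G^+)$ on $\{s\notin\mathcal J\}$.

Beyond $\mathcal O$, Tx 1 learns from $G^+$ only the sets $\mathcal J$, which cost $o(1)$. So $H(\lambda|W_1,G^+)\ge m-o(1)$, and hence $h(\lambda_s|W_1,G^+,\lambda^{s-1})\approx1$ for every $s$. Here $\lambda^{s-1}=(\lambda_1,\dots,\lambda_{s-1})$. Lemma 2, with $B=(G^+,\lambda^{s-1})$, now gives
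$$h(\lambda_s|G^+,\lambda^{s-1})\gtrsim1+\mathbb 1\{s\notin\mathcal J\}.$$
Summing over $s$ and using Lemma 6, we get $I(W_1;\lambda|G^+)\ge m-\mu-o(1)$. The first term in Lemma 4 must then be $o(1)$. Consequently,
$$H(\mathcal J,Q_{\mathcal J}|G^{(1)})=o(1). \tag{20}$$

*Step 2: Entropy of the lines.* The pair $(\lambda,G^{(2)})$ is a function of $(\mathcal O,W_2,Y^{j-1})$, so all labels $\eta_s$ are hidden from it. Lemma 2 and the chain rule give
$$H(\lambda|G^{(2)})\ge2H(\lambda|W_1,G^{(2)})-o(1). \tag{21}$$
Together with Lemma 4, this yields
$$H(\lambda|G^{(2)})\le2I(W_1;\lambda|G^{(2)})+o(1)\le2(m-\mu)+o(1). \tag{22}$$
Inequality (21) also holds when nothing is disclosed. With (15), it then gives
$$H(\lambda,\zeta|Y^{j-1})\ge2m+\alpha-o(1). \tag{23}$$

*Step 3: Both records together.* Disclose both records to an observer of the outputs. By (20), the pair $(\mathcal J,Q_{\mathcal J})$ costs $o(1)$. With probability $1-o(1)$ it contains all redeemed labels of types below $t$. The issued labels in $\mathcal O$ then cost at most $\alpha^*+o(1)$. The lines cost at most $2\mu$, and each $r=\ell(\xi)-\gamma$ is free. By Lemma 3 and (23),
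$$H(\lambda,\zeta|G^{(1)},G^{(2)})\ge2(m-\mu)+\alpha-\alpha^*-o(1).$$
By (20) and Lemma 6, $H(\zeta|G^{(1)})\le\alpha-\alpha^*+o(1)$. Therefore $H(\lambda|G^{(1)},G^{(2)})\ge2(m-\mu)-o(1)$.

Comparing with (22) and using (20) again, we get $I(\lambda;G^+|G^{(2)})=o(1)$. On $\{s\in\mathcal J\}$, the variable $G^+$ contains $Q_s$. On this event, (16) and Lemma 2 give
$$h(\lambda_s|G^{(2)})\approx h(\lambda_s|G^+,G^{(2)})\lesssim h(\lambda_s|Q_s,G^{(2)})\lesssim\tfrac12h(\lambda_s|G^{(2)}).$$
Hence $\beta_s(\mathcal O)\lesssim h(\lambda_s|G^{(2)})\approx0$ on $\{s\in\mathcal J\}$. ∎

From now on, $1/p$ is an integer with $1/p\ge3$. Let $\mathcal I_1,\dots,\mathcal I_{1/p}$ be the classes of a uniformly random coloring of $[n]$. For a fixed type $t$, write $F(\mathcal I)=F_t(\{t\}\times\mathcal I)$.

**Lemma 8.** *We have $\mathbb EF(\mathcal I_1)=p+o(1)$ and $\mathbb E[F(\mathcal I_1)F(\mathcal I_2)]=o(1)$.*

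*Proof.* Put $\mathcal N_l=(\{t\}\times\mathcal I_l)^c$.

- For $s<t$, Lemmas 6 and 7 give $\beta_s(\mathcal N_l)\lesssim\beta_s(\mathcal O_{t,\emptyset})\approx0$.
- For $s>t$, Lemmas 5 and 6 give $\beta_s(\mathcal N_l)\lesssim\beta_s(\mathcal O_{t,\mathcal I_l}^c)\approx0$.

By Lemma 5, it follows that $\mathbb E\beta_t(\mathcal N_l)\ge p-o(1)$. Lemma 5, (17) and (18) also give
$$\beta_t(\mathcal N_l)\lesssim F(\mathcal I_l)\lesssim F_t(\mathcal O_{t,\mathcal I_l}).$$
The last term has mean $p+o(1)$, so both relations hold with $\approx$. This proves the first claim.

Since $\mathcal O_{t,\mathcal I_1}\subseteq\mathcal N_2$, Lemma 7 now gives
$$F(\mathcal I_1)F(\mathcal I_2)\lesssim F_t(\mathcal O_{t,\mathcal I_1})\,\beta_t(\mathcal O_{t,\mathcal I_1})\approx0.\qquad∎$$

### D. Extracting the Pointers

Add dummy tokens with zero labels at time 0. Let $\mathcal I^*\subseteq[n]$ be an independent $2p$-random set. From here on, a token set $\mathcal O$ *may depend on the messages*. Let $\mathsf V^*(\mathcal O)$ consist of $\mathcal I^*,\mathcal O,W_2,Y^{j-1}$ and the labels of all tokens in $\mathcal O\cup([m]\times\mathcal I^*)$ issued before time $j$.

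**Lemma 9.** *There are maps $\pi_t$, depending on $(W_1,W_2)$, with $\pi_t(0)=0$ and $\pi_t(j)<j$, such that for every $\mathcal O$,*
$$h(\eta_t|\mathsf V^*(\mathcal O))\approx0\quad\text{on the event }\{(t,\pi_t(j))\in\mathcal O\}.$$

*Proof.* For fixed $(W_1,W_2,j)$, the quantity $F(\mathcal I)$ is a Boolean function of $\mathcal I\cap[j-1]$. Let $\nu$ and $\nu_2$ be the conditional means of $F(\mathcal I_1)$ and $F(\mathcal I_1)F(\mathcal I_2)$. From
$$\sum_lF(\mathcal I_l)\le1+\sum_{l<l'}F(\mathcal I_l)F(\mathcal I_{l'})$$
we get $\nu\le p+\nu_2/p$. By Lemma 8, therefore, $\nu=p+o(1)$ and $\nu_2=o(1)$ outside an event of probability $o(1)$. In particular $n\to\infty$, because $F$ is constant when $j=1$. Fix $(W_1,W_2,j)$ outside this event.

*The function $F$ is nearly linear.* Put $\sigma^2=p(1-p)$, $\theta=p/(1-p)$, and $\chi_i=(\mathbb 1\{i\in\mathcal I\}-p)/\sigma$. Expand $F$ in the orthonormal products of the $\chi_i$. Let $w_d$ be the sum of the squared coefficients of degree $d$. Since $\mathbb E[\chi_i(\mathcal I_1)\chi_i(\mathcal I_2)]=-\theta$,
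$$\nu_2=\nu^2+\sum_{d\ge1}(-\theta)^dw_d,\qquad\sum_{d\ge1}w_d=\nu(1-\nu).$$
It follows that
$$\sum_{d\ge2}\big(\theta+(-\theta)^d\big)w_d=\nu_2-\nu^2+\theta\nu(1-\nu)=o(1).$$
Every coefficient on the left is at least $\theta-\theta^3>0$. So $F-\nu$ is within $o(1)$ in mean square of its linear part $\Lambda=\sum_ic_i\chi_i$.

*One coordinate dominates.* For fixed $p$, the fourth moment of $\Lambda$ is bounded. By Cauchy–Schwarz, the third moments of $\Lambda$ and $F-\nu$ thus differ by $o(1)$:
$$\frac{1-2p}{\sigma}\sum_ic_i^3=\sigma^2(1-2p)+o(1).$$
Since $\sum_ic_i^2\le\sigma^2+o(1)$, we get $\max_ic_i\ge\sigma-o(1)$.

For all $(W_1,W_2)$ and $j\ge2$, let $\pi=\pi_t(j)\in[j-1]$ maximize $c_i$, and put $\pi_t(1)=0$. Since $c_i=\sigma\,\mathbb E_{\mathcal I}[F(\mathcal I\cup\{i\})-F(\mathcal I\setminus\{i\})]$, a $p$-random set $\mathcal I$ satisfies
$$\mathbb E\big[F(\mathcal I\cup\{\pi\})-F(\mathcal I\setminus\{\pi\})\big]=1-o(1). \tag{24}$$

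*A short list.* The observer need not know $\pi$, so we construct a list of candidate labels. For each possible label $y$, let
$$F^y(\mathcal I)=\mathbb 1\big\{\Pr(\eta_t=y\mid\mathsf V_2(\{t\}\times\mathcal I))\ge2^{-\sqrt L}\big\}.$$
Then $\sum_yF^y\le2^{\sqrt L}$ and $F^{\eta_t}=F$. Let $\mathcal R$ be a uniformly random subset of $\mathcal I^*$, and put
$$\partial_{i,y}=\mathbb E_{\mathcal R}\big[F^y(\mathcal R\cup\{i\})-F^y(\mathcal R\setminus\{i\})\big],\qquad i\in[j-1].$$
Bessel's inequality on the uniform cube gives $\sum_{i\in\mathcal I^*}\partial_{i,y}^2\le4\,\mathbb E_{\mathcal R}F^y(\mathcal R)$. Moreover, $\partial_{i,y}$ does not depend on whether $i\in\mathcal I^*$. Hence
$$\mathbb E\sum_{i,y}\partial_{i,y}^2\le\frac2p\,2^{\sqrt L}.$$

From $\mathsf V^*(\mathcal O)$ one can compute the list of all $y$ such that $\partial_{i,y}\ge1/2$ for some $i\in[j-1]$ with $(t,i)\in\mathcal O$. Its expected size is at most $(8/p)2^{\sqrt L}=q^{o(1)}$. The set $\mathcal R$ is $p$-random, so (24) shows that $\partial_{\pi,\eta_t}\ge1/2$ with probability $1-o(1)$. In that case the list contains $\eta_t$ whenever $(t,\pi)\in\mathcal O$. The claim follows from (16) and Jensen's inequality. ∎

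### E. The Pointers Satisfy the Formula

For $\tau=(ab=c)$, define the *parents* of composite tokens as follows:

- the parents of $(\tau',i)$ are $(a,i)$ and $(c,i)$;
- the parents of $(\tau'',i)$ are $(b,i)$ and $(\tau',\pi_{\tau'}(i))$.

The *sources* of a composite token are its ancestors of simple type, of which there are at most three. A simple token is its own source. Call $\mathcal O$ *closed* if it contains the parents of all its members.

Let $\mathcal O$ be closed, and disclose $\mathsf V^*(\mathcal O)$ to Tx 2. In Lemma 3, take $B_i=(\mathcal I^*,W_2,Y^{i-1})$ and $\Delta_0=\mathcal O$. The set $\mathcal O$ has $O(n)$ bits, so it costs $o(1)$. The labels issued at times in $\mathcal I^*$ cost at most $2pm$. By (10), closedness and Lemma 9, the payloads of the tokens in $\mathcal O$ cost $o(1)$. Only their serial numbers remain. With (15), this gives
$$\sum_t\alpha_t\Pr(\mathcal E_t)\le\sum_t\alpha_t\Pr\big((t,j)\in\mathcal O\big)+2pm+o(1) \tag{25}$$
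for any events $\mathcal E_t$ on which $h(\zeta_t|\mathsf V^*(\mathcal O))\approx0$. From here on, we go far enough in the sequence to absorb $o(1)$ into $O(p)$.

*1) The pointers are almost injective:* Let $\mathcal O$ consist of all tokens of types below $t$, together with $\{t\}\times\pi_t([n])$. This set is closed. By Lemma 9, we may take $\mathcal E_s$ to be the sure event for all $s\le t$. Then (25) gives
$$\mathbb E\big|[n]\setminus\pi_t([n])\big|\le O(p)\,n. \tag{26}$$
Consequently, every set $\mathcal O$ satisfies
$$\Pr\big((t,\pi_t(j))\in\mathcal O\big)\ge\Pr\big((t,j)\in\mathcal O\big)-O(p). \tag{27}$$

*2) Equal values have the same source:* Call $j$ *bad* if, for some letter $d$ and composite type $t$, the label $\eta_d$ equals a payload of $\eta_t$ although $(d,\pi_d(j))$ is not a source of $(t,\pi_t(j))$.

Select each simple token independently with probability $1/2$. Let $\mathcal O$ consist of the tokens whose sources are all selected. This set is closed, and Lemma 9 lets us start from $\mathcal E_s=\{(s,\pi_s(j))\in\mathcal O\}$.

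Suppose that $j$ is bad, with witnesses $d$ and $t$. With conditional probability at least $1/16$, we have $(t,\pi_t(j))\in\mathcal O$ and $(d,\pi_d(j))\notin\mathcal O$. On this event $\zeta_d=\eta_d$ is a field of $\eta_t$, so $h(\zeta_d|\mathsf V^*(\mathcal O))\approx0$ by Lemma 9 and (16). We may therefore add this event to $\mathcal E_d$, from which it is disjoint. Now (25) and (27) give
$$\Pr(j\text{ is bad})\le O(p). \tag{28}$$

*3) Conclusion:* By (26) and (28), we can fix a message pair for which only $O(p)n$ times are bad and each $\pi_t$ misses only $O(p)n$ values. Then all but $O(p)n$ times $j$ have the following three properties:

- $j$ is not bad;
- every $\pi_{\tau''}(j)$ is nonzero and not bad;
- for every letter $b$, the time $j$ is the only preimage of $\pi_b(j)$ under $\pi_b$.

Take such a $j$, and let $\tau=(ab=c)$ be an equation with $\omega''_\tau=\eta_c$ at time $j$. Put $i=\pi_{\tau''}(j)$ and $i'=\pi_{\tau'}(i)$. The sources of $(\tau'',i)$ are $(b,i)$, $(a,i')$ and $(c,i')$. We identify three pointers:

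- At time $j$, the label $\eta_c$ is a payload of $\eta_{\tau''}$. Since $c\notin\{a,b\}$, we get $\pi_c(j)=i'$.
- At time $i$, the label $\eta_a$ is a payload of $\eta_{\tau'}$. Hence $\pi_a(i)=i'$.
- At time $j$, the label $\eta_b$ is a payload of $\eta_{\tau''}$. Hence either $\pi_b(j)=i$, or $a=b$ and $\pi_b(j)=i'=\pi_b(i)$. The third property excludes the second case.

Thus $\pi_a(\pi_b(j))=\pi_c(j)$, so $\tau$ holds at $j$. The input at time $j$ lies in $\mathcal X_1$ and $\Phi$ is monotone, so $\Phi$ holds at $j$.

The maps $\pi_a$ therefore form an $O(p)$-model of $\Phi$. Since $p$ can be arbitrarily small, $\Phi$ is satisfiable. ∎
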